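\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\Col}{\mathscr C}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Quantum Boltzmann dynamics at the kinetic time scale]{Quantum Boltzmann dynamics at the kinetic time scale in spatially inhomogeneous fermion gases}
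\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider fermions in dimension $d\ge2$, far from equilibrium, in the weak coupling limit. The Hamiltonian is deterministic and translation invariant. It has kinetic energy $|p|^2/2$ and a two-body interaction of strength $\lambda$, with a cutoff on grazing collisions and on large momenta. Suppose that the interaction is taken in the secular approximation, that is, averaged along the free flow over times of order $\lambda^{-1}$. We prove that the phase space distribution then converges to the solution of the nonlinear, spatially inhomogeneous quantum Boltzmann equation for times $t=T\lambda^{-2}$ with $T\le T_0$. Without the averaging, we prove for homogeneous data that the collision operator gives the leading correction up to the time $\lambda^{-2}$ divided by a power of $|\log\lambda|$. Nothing is assumed about the evolved state.
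\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The kinetic equation of Nordheim \cite{N} and of Uehling and Uhlenbeck \cite{UU} describes collisions between particles that obey the exclusion principle. For weakly interacting spinless fermions with phase space distribution $f=f_T(X,p)$, it is
\begin{equation}\label{UU}
\partial_Tf+p\cdot\nabla_Xf=\Col[f],
\end{equation}
\begin{equation}\label{C}
\Col[f](p_1)=\frac{\pi}{(2\pi)^{2d}}\int_{\R^{2d}}W(\vec p\,)^2\,\delta(\Delta E(\vec p\,))\big(\widetilde f_1\widetilde f_2f_3f_4-f_1f_2\widetilde f_3\widetilde f_4\big)\,dp_2\,dp_3 .
\end{equation}
Here $p_4=p_1+p_2-p_3$, $f_j=f(X,p_j)$, $\widetilde f=1-f$, and
$\Delta E(\vec p\,)=\frac12(|p_1|^2+|p_2|^2-|p_3|^2-|p_4|^2)$. The function $W$ is the antisymmetrized matrix element of the interaction. A pair potential $v$ gives $W=\hat v(p_1-p_3)-\hat v(p_1-p_4)$.

Equation \eqref{UU} is expected to follow from the Schr\"odinger equation in the \emph{weak coupling limit} \cite{Sp}. If $\lambda$ is the coupling constant and $N$ the number of particles, this is the limit $\lambda\to0$ with
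\begin{equation}\label{scaling}
X=\lambda^2x,\qquad T=\lambda^2t,\qquad N\simeq\lambda^{-2d}.
\end{equation}
The perturbation series in this regime was studied in \cite{Hu,HL,LS,BCEP1,BCEP2}, without a bound on its remainder. Other derivations assume that the evolved state stays quasi-free \cite{ESY} or regular \cite{CH}.

Two recent results for fermions do control all errors. C\'ardenas and Chen \cite{CC} showed that a discrete form of \eqref{C} gives the first correction to homogeneous perturbations of the Fermi ball. In their scaling window this correction tends to zero, and they leave inhomogeneous systems open. Madsen, Nam, Spohn and Tran \cite{MNST} reached short kinetic times for a two-point time correlation in thermal equilibrium. There the state does not change, and the limit involves only the collision frequency.

This leaves the following question.

\smallskip
\noindent\emph{Can a change of order one in the distribution of an inhomogeneous Fermi gas be derived from Hamiltonian dynamics in the scaling \eqref{scaling}, with no noise and no hypothesis on the state at later times?}

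\subsection{Description of main results}
We give a positive answer for a class of two-body Hamiltonians. Let $H_0$ be the kinetic energy. Let $V$ be a two-body interaction whose kernel $W$ is smooth, compactly supported, and zero near grazing collisions. Its \emph{secular approximation} is
\begin{equation}\label{secular}
V_\lambda=\int_\R\check\chi(\theta)\,e^{i\theta H_0/\lambda}\,V\,e^{-i\theta H_0/\lambda}\,d\theta,
\qquad \chi(y)=\int_\R\check\chi(\theta)e^{i\theta y}\,d\theta ,
\end{equation}
where $\chi$ is a smooth cutoff with $\chi(0)=1$. This is again a translation invariant two-body interaction. It has the same matrix elements as $V$ on the energy shell, so it leads to the same collision operator.

Theorem \ref{thm1} concerns $H_0+\lambda V_\lambda$ and quasi-free initial states with a continuous profile $f_0(X,p)$. It states that the phase space distribution converges to the solution of \eqref{UU} on an interval $0<T\le T_0$ that does not depend on $\lambda$. Its fluctuations are $O(N^{-1/2})$. The profile need not be close to an equilibrium. This is a statement of the type of Lanford's theorem \cite{La}.

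Theorem \ref{thm2} concerns the unaveraged Hamiltonian $H_0+\lambda V$ and homogeneous data. It states that the momentum distribution satisfies
\[
F_t=F_0+\lambda^2t\,\Col[f_0]+o(\lambda^2t)\qquad\text{in }\ell^\infty,\qquad \lambda^{-1}\le t\le\lambda^{-2}|\log\lambda|^{-13}.
\]

\subsection{Discussion}

\begin{remark}
The averaging in \eqref{secular} removes transitions with $|\Delta E|\gg\lambda$. The energy resolution at the kinetic time is $\lambda^2$, which is much finer. The delta function in \eqref{C} is therefore produced by the dynamics and not by the cutoff.
\end{remark}

\begin{remark}
We do not prove the weak coupling conjecture for a fixed local pair potential. Our results fall short of it in four ways.
\begin{enumerate}
\item Grazing collisions and large momenta are cut off. This excludes local potentials.
\item The kinetic time is reached only for $V_\lambda$. For $V$ itself we lose a logarithm at each vertex, in Lemma \ref{lem:dom}.
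\item The time $T_0$ is small.
\item The profile $f_0$ must stay away from $0$ and $1$ where the interaction acts. A Fermi ball at positive temperature is allowed, but one at zero temperature is not.
\end{enumerate}
\end{remark}

\subsection{Strategy}
The difficulty is the remainder of the perturbation series. It is evaluated in the evolved state, about which nothing is known.

\emph{Step 1.} Fermion fields are bounded operators. Because of this, an error in the Heisenberg equation grows at most by the factor $e^{C\lambda t}=e^{CT/\lambda}$. It is therefore enough to solve that equation with precision $e^{-c/\lambda}$. For this we expand up to an order comparable to $1/\lambda$, where the number of Feynman graphs is far too large to estimate them one by one.

\emph{Step 2.} We pass to wave packets of size $1/\lambda$, which keep their shape up to the kinetic time. In these variables we can take absolute values and drop the time ordering at a constant cost per vertex. Each tree of the expansion is then dominated by a polynomial with nonnegative coefficients in commuting Gaussian variables.

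\emph{Step 3.} We bound the Lipschitz constants of these polynomials by induction on the tree. This sums all Wick pairings at once. The term of order $n$ is bounded by $C^n(T+n\lambda)^{n/2}$, up to logarithms for small $n$. The bound is useful for $n\le c/\lambda$, which is what Step 1 needs when $T$ is small.

\emph{Step 4.} We compute the limit of each term of fixed order and sum the limits.

\subsection{Organization of this article}
Section \ref{s:main} states the results and Section \ref{s:prel} sets up the expansion. Steps 2 and 3 are carried out in Sections \ref{s:tb1} and \ref{s:tb2}, Step 4 in Section \ref{s:lead}, and Step 1 in Section \ref{s:sub}. Section \ref{s:proof} completes the proofs.

\subsection{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, and $|x|$ is the distance to the origin if $x$ lies on a torus. The symbol $B^\#$ means $B$ or $B^*$. Constants $C,c$ may depend on $d$ and on the data $W,\chi,g,\eta$ introduced below, but never on $\lambda$ or $t$. Outside Section \ref{s:lead} they do not depend on the order of the expansion. We always take $\lambda$ small. We use the Schur test freely: the norm of a matrix is at most the larger of its maximal absolute row sum and column sum. We denote this larger sum by $\|\cdot\|_S$.

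\section{Main results}\label{s:main}

\subsection{The model}
Let $d\ge2$, $\ell\in\mathbb N$ and $\lambda=1/\ell$. We work on $\Lambda=(\R/2\pi\ell^2\Z)^d$, so that $X=\lambda^2x$ ranges over $\T^d=(\R/2\pi\Z)^d$. The momenta lie in $\Lambda^*=\ell^{-2}\Z^d$, and $\{a_p,a_q^*\}=\1_{p=q}$. The Hamiltonian on the fermionic Fock space is
\begin{equation}\label{H}
H=\sum_p\frac{|p|^2}2a_p^*a_p+\frac{\lambda}{4|\Lambda|}\sum_{p_1+p_2=p_3+p_4}W(\vec p\,)\,\chi\big(\Delta E(\vec p\,)/\lambda\big)\,a_{p_1}^*a_{p_2}^*a_{p_4}a_{p_3}.
\end{equation}
We consider two cases.
\begin{itemize}
\item[(S)] The function $\chi\in C_c^\infty(\R)$ is real and even, with $\chi(0)=1$. This is the secular interaction \eqref{secular}.
\item[(F)] $\chi\equiv1$. This is the fixed interaction $V$.
\end{itemize}

\subsection{Assumptions and definitions}

\begin{condition}\label{c:W}
The function $W\in C_c^\infty(\R^{4d})$ is real. For $p_1+p_2=p_3+p_4$ it satisfies
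\[
W(p_1,p_2,p_3,p_4)=-W(p_2,p_1,p_3,p_4)=W(p_3,p_4,p_1,p_2).
\]
There are $R,r>0$ such that on its support $|p_j|\le R$ for all $j$, and $|p_i-p_j|\ge r$ for $i\ne j$.
\end{condition}

On the energy shell the last requirement is a cutoff on small scattering angles and small relative velocities. An example is the Born amplitude of a pair potential multiplied by a symmetric cutoff function. The interaction involves finitely many modes, so $H$ is self-adjoint.

\emph{Wave packets.} Fix a real $g\in C_c^\infty((-1,1)^d)$ with $\sum_{n\in\Z^d}g(\cdot-n)^2=1$. For a label $\alpha=(x_\alpha,p_\alpha)$ with $x_\alpha\in(\pi\ell\Z/2\pi\ell^2\Z)^d$ and $p_\alpha\in\ell^{-1}\Z^d$, let $\phi_\alpha\in L^2(\Lambda)$ have the Fourier coefficients
\[
\hat\phi_\alpha(p)=(2\ell)^{-d/2}g\big(\ell(p-p_\alpha)\big)e^{-ip\cdot x_\alpha}.
\]
Then $\|\phi_\alpha\|^2=2^{-d}$. Put $X_\alpha=\lambda^2x_\alpha$. For a function $h$ on $\T^d\times\R^d$, write $h_\alpha=h(X_\alpha,p_\alpha)$ and
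\[
\Op(h)=\sum_\alpha h_\alpha|\phi_\alpha\rangle\langle\phi_\alpha| .
\]
Summing over $x_\alpha$ shows that
\begin{equation}\label{mult}
\text{if $h=h(p)$, then $\Op(h)$ is the Fourier multiplier }\sum_{n\in\Z^d}h(n/\ell)\,g(\ell p-n)^2 .
\end{equation}
In particular $\Op(1)=1$.

\begin{condition}\label{c:f}
The profile $f_0\in C_c(\T^d\times\R^d)$ satisfies $0\le f_0\le1$. For some $\eta>0$ we have $\eta\le f_0\le1-\eta$ whenever $|p|\le R+1$. The initial state $\nu$ is the gauge invariant quasi-free state with one-particle density matrix $\Op(f_0)$.
\end{condition}

The mean particle number is then of order $\lambda^{-2d}$, as in \eqref{scaling}. We set $\nu_t=\nu(e^{itH}\,\cdot\,e^{-itH})$ and test the phase space distribution with the observables
\[
\mathcal F(\varphi)=(2\pi\lambda^2)^d\,d\Gamma(\Op(\varphi)).
\]
Modes with $|p|>R$ move freely, so we only consider $\varphi$ supported in $|p|\le R$.

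\subsection{Statement of the main theorem}

\begin{theorem}\label{thm1}
Assume Conditions \ref{c:W} and \ref{c:f}, and consider case {\rm(S)}. There is $T_0=T_0(d,W,\chi,g,\eta)>0$ such that \eqref{UU} has a unique bounded continuous mild solution $f_T$ on $[0,T_0]$ with datum $f_0$, and the following holds. For $0<T\le T_0$, $t=T/\lambda^2$, and every real continuous $\varphi$ supported in $|p|\le R$,
\begin{equation}\label{main}
\lim_{\lambda\to0}\nu_t(\mathcal F(\varphi))=\int_{\T^d\times\R^d}\varphi\,f_T\,dX\,dp ,
\qquad
\Var_{\nu_t}\mathcal F(\varphi)\le C\|\varphi\|_\infty^2\lambda^{2d}.
\end{equation}
\end{theorem}

\subsection{A fixed interaction}
Let $F_t(p)=\nu_t(a_p^*a_p)$ be the momentum distribution.

\begin{theorem}\label{thm2}
Assume Conditions \ref{c:W} and \ref{c:f} with $f_0=f_0(p)$, and consider case {\rm(F)}. Then, uniformly for $\lambda^{-1}\le t\le\lambda^{-2}|\log\lambda|^{-13}$,
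\[
\lim_{\lambda\to0}\ \sup_{p\in\Lambda^*}\Big|\frac{F_t(p)-F_0(p)}{\lambda^2t}-\Col[f_0](p)\Big|=0 .
\]
\end{theorem}

\subsection{Comparison}
\begin{enumerate}
\item The results of \cite{CC} allow local potentials and zero temperature. They concern a box of fixed size, a coupling below $N^{-3/2}$, and a discrete collision operator. Theorem \ref{thm2} gives the analogous expansion in the scaling \eqref{scaling}, with the continuum operator, in a window that is optimal up to logarithms. Theorem \ref{thm1} goes beyond the first correction and treats inhomogeneous data.

\item The work \cite{MNST} treats local potentials on $\Z^d$, $d\ge4$, under assumptions on the dispersion relation. Its initial state is stationary. Keldysh and cumulant methods for nonstationary fermions are developed in \cite{AS,LP}, where the kinetic limit is left open.

\item For classical waves, the homogeneous kinetic equation was derived by Deng and Hani \cite{DH}; see also \cite{CG}. For the inhomogeneous setting see \cite{ACG}, which reaches the kinetic time up to a small power. From these works we take the idea of building an approximate solution out of trees and then proving its stability. They expand to at most logarithmic order and control the linearized flow for typical data. We use only the trivial growth rate, and compensate by expanding to order $1/\lambda$.

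\item Several other ingredients are known. The identification of the leading graphs goes back to \cite{Hu,HL,LS}. They are the regular couples of \cite{DH} and the melonic graphs of tensor models \cite{BGRR}. Wave packets were used for linear kinetic limits in \cite{He}. The bound of an odd operator by its anticommutator is used for density matrices in \cite{Ch}.
\end{enumerate}

\section{Preliminaries}\label{s:prel}

\subsection{Wave packet variables}
Let $I=\{\alpha:|p_\alpha|\le R+1\}$, so that $|I|\simeq\ell^{2d}$. Introduce independent fermion modes $a_\alpha$, $\alpha\in I$, in the product state with occupation numbers $f_\alpha=f_0(X_\alpha,p_\alpha)\in[\eta,1-\eta]$. For $|p|\le R+\frac12$ the operators $\sum_\alpha\hat\phi_\alpha(p)a_\alpha$ satisfy the CAR, and their state is quasi-free with the matrix $\Op(f_0)$. We therefore identify them with the $a_p$. We denote the product state again by $\nu$, and its density matrix by $\varrho$. For any family of operators $(Y_\alpha)$ and $u\in\C^I$ we write $Y(u)=\sum_\alpha\bar u_\alpha Y_\alpha$.

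Set $\|Y\|_\nu=\nu(Y^*Y)^{1/2}=\|Y\varrho^{1/2}\|_{\rm HS}$. We use the Araki--Wyss representation
\[
a_\alpha=\sqrt{1-f_\alpha}\,b_\alpha+\sqrt{f_\alpha}\,c_\alpha^*
\]
on the fermionic Fock space over $\C^I\oplus\C^I$, with vacuum $\Omega$. In it $\|Y\|_\nu=\|Y\Omega\|$. Let $\Pi_k$ be the projection onto at most $k$ particles of type $b$ or $c$. A polynomial of degree $m$ in the $a_\alpha^\#$ raises this number by at most $m$.

Finally, put $Y^\sigma=\varrho^{-1/2}Y\varrho^{1/2}$. This homomorphism multiplies $a_\alpha$ by $(f_\alpha/(1-f_\alpha))^{1/2}$ and $a_\alpha^*$ by the reciprocal. Both factors are at most $\eta^{-1/2}$.

\subsection{The interaction picture}
In the interaction picture the Hamiltonian is $\mathcal V(s)=\frac14\sum V_{\alpha\beta\gamma\delta}(s)a_\alpha^*a_\beta^*a_\delta a_\gamma$, where
\begin{equation}\label{V}
V_{\alpha\beta\gamma\delta}(s)=\frac\lambda{|\Lambda|}\sum_{p_1+p_2=p_3+p_4}W\,\chi(\ell\Delta E)\,e^{is\Delta E}\,\overline{\hat\phi_\alpha(p_1)\hat\phi_\beta(p_2)}\,\hat\phi_\gamma(p_3)\hat\phi_\delta(p_4).
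\end{equation}
Let $U(s)$ be its propagator, and let $a_\alpha(s)=U(s)^*a_\alpha U(s)$. Then
\begin{equation}\label{heis}
i\partial_sa(s)=\mathsf V_s\big(a(s),a(s),a(s)\big),\qquad
\mathsf V_s(Y^1,Y^2,Y^3)_\alpha=\frac12\sum_{\beta,\gamma,\delta}V_{\alpha\beta\gamma\delta}(s)\,Y_\beta^{1*}Y^2_\delta Y^3_\gamma .
\end{equation}
The statistics of $d\Gamma(\Op(\varphi))$ in $\nu_t$ are those of $\mathcal A(t)=\sum A_{\alpha\beta}a_\alpha(t)^*a_\beta(t)$ in $\nu$, where
\[
A_{\alpha\beta}=\big\langle e^{-it|p|^2/2}\phi_\alpha,\Op(\varphi)\,e^{-it|p|^2/2}\phi_\beta\big\rangle .
\]

\begin{lemma}\label{lem:local}
There is a finite complex measure $\mu$, independent of $\ell$ and $s$, such that
\[
\mathsf V_s(Y^1,Y^2,Y^3)_\alpha=\lambda\int d\mu\int_\Lambda dx\ u^0_{x,\alpha}\,Y^1(u^1_x)^*\,Y^2(u_x^2)\,Y^3(u_x^3).
\]
The vectors $u_x^j\in\C^I$ depend on $s$ and on the variable of $\mu$. They satisfy $|u_x^j|\le C$ and $\int_\Lambda|u_x^j\rangle\langle u_x^j|\,dx\le1$.
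\end{lemma}

\begin{proof}
Let $0\le\zeta\le1$ equal $1$ for $|p|\le R$ and vanish for $|p|\ge R+\frac12$. Then $W=W\prod_j\zeta(p_j)$. Write $W$, and in case (S) also $\chi$, as Fourier integrals. Write momentum conservation as $|\Lambda|^{-1}\int_\Lambda e^{-ix\cdot(p_1+p_2-p_3-p_4)}dx$. The sum \eqref{V} now factorizes. We get $u^j_{x,\alpha}=\jb{\phi_\alpha,w^j_x}$, where $w_x^j$ has Fourier coefficients $|\Lambda|^{-1/2}m_j(p)e^{-ip\cdot x}$ with $|m_j|=\zeta$. Both bounds follow from Parseval's identity and $\Op(1)=1$.
\end{proof}

\subsection{Tree expansion}
The Taylor coefficients of $a(s)$ with respect to a constant multiplying $\mathcal V$ are $a^{(0)}=a$ and
\begin{equation}\label{trees}
a^{(n+1)}(s')=-i\sum_{n_1+n_2+n_3=n}\int_0^{s'}\mathsf V_s\big(a^{(n_1)}(s),a^{(n_2)}(s),a^{(n_3)}(s)\big)\,ds .
\end{equation}
Thus $a^{(n)}$ has degree $2n+1$. It is a sum over the ternary trees with $n$ internal vertices, of which there are at most $7^n$.

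\section{Tool Box I: Wave packet estimates}\label{s:tb1}

From now on $\ell\le t\le T_0\ell^2$ and $T=t/\ell^2$. We measure time by $\theta=s/\ell$, and always $|\theta|\le4t/\ell$. In units of $\ell$, the packet $\phi_\alpha$ is centered at
\[
\xi_\alpha(\theta)=x_\alpha/\ell+\theta p_\alpha\in(\R/2\pi\ell\Z)^d .
\]
For a quadruple $(\alpha,\beta,\gamma,\delta)$, let $\diam(\theta)$ be the diameter of the set of the four centers, and let $E=\Delta E(p_\alpha,p_\beta,p_\gamma,p_\delta)$. Let $\mathcal R$ be the set of quadruples with $|p_\alpha+p_\beta-p_\gamma-p_\delta|\le4\sqrt d/\ell$ whose four momenta are pairwise at distance at least $r/2$.

We use three elementary facts. First, for fixed $p_\beta$, $\theta$ and $\xi$,
\begin{equation}\label{lattice}
\sum_{x_\beta}\jb{\xi_\beta(\theta)-\xi}^{-d-1}\le C .
\end{equation}
Second, packets with different velocities meet only once. Indeed, if $T_0$ is small in terms of $R$, their relative motion does not wind around the torus. Hence, for $|p_\alpha-p_\beta|\ge r/4$,
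\begin{equation}\label{cross}
|\theta-\theta'|\le C\big(|\xi_\alpha(\theta)-\xi_\beta(\theta)|+|\xi_\alpha(\theta')-\xi_\beta(\theta')|\big),
\qquad
\int\jb{\xi_\alpha(\theta)-\xi_\beta(\theta)}^{-2}d\theta\le C .
\end{equation}
Third, if any two of the four momenta are fixed, then uniformly in $\omega\in\R$,
\begin{equation}\label{shell}
\sum_{\text{other two momenta}}\1_{\mathcal R}\,\jb{\ell(E+\omega)}^{-2}\le C\ell^{d-1}.
\end{equation}
To see this, note that one free momentum determines the other up to boundedly many choices. For each choice, $E$ is a polynomial of degree at most two in the free momentum. Its gradient is, up to a sign, the difference of the two summed momenta. So one partial derivative is bounded below, and the sum over that coordinate is $O(1)$.

\begin{lemma}\label{lem:packet}
Replace $\chi(\ell\Delta E)$ in \eqref{V} by $\chi_1(\ell(\Delta E+\omega))$, where $\chi_1$ is a Schwartz function and $\omega\in\R$. Then, for every $K$,
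\[
|V_{\alpha\beta\gamma\delta}(\ell\theta)|\le C_K\,\ell^{-d-1}\,\1_{\mathcal R}\,\jb{\ell(E+\omega)}^{-K}\jb{\diam(\theta)}^{-K}.
\]
The constant depends on $\chi_1$ through finitely many seminorms.
\end{lemma}

\begin{proof}
The sum vanishes outside $\mathcal R$. Write $p_1=p_\alpha+u_1/\ell,\dots,p_4=p_\delta+u_4/\ell$, with $u_j\in\ell^{-1}\Z^d\cap(-1,1)^d$, and eliminate $u_4$. Up to a constant, the total phase is
\[
u_1\cdot(\xi_\alpha-\xi_\delta)+u_2\cdot(\xi_\beta-\xi_\delta)-u_3\cdot(\xi_\gamma-\xi_\delta)+\frac\theta{2\ell}\big(|u_1|^2+|u_2|^2-|u_3|^2-|u_4|^2\big).
\]
Since $|\theta|\le\ell$, we can put the quadratic part into the amplitude. We have $\ell\Delta E=\ell E+O(1)$, with bounded derivatives in $u$. So all derivatives of the amplitude are $O(\jb{\ell(E+\omega)}^{-K})$. Poisson summation gives the decay in $\diam(\theta)$, with the prefactor $\lambda|\Lambda|^{-1}(2\ell)^{-2d}\ell^{3d}=C\ell^{-d-1}$.
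\end{proof}

Our majorants for the time-integrated vertex are the nonnegative tensors
\[
M^\omega_{\alpha\beta\gamma\delta}=\ell^{-d}\,\1_{\mathcal R}\,\jb{\ell(E+\omega)}^{-2}\int_{|\theta|\le4t/\ell}\jb{\diam(\theta)}^{-10d}\,d\theta .
\]

\begin{lemma}\label{lem:schur}
Let $M=M^\omega$. Let $S_j$ be the supremum of the sums of $M$ in which $j$ of the four indices are held fixed. Then
\begin{equation}\label{S}
S_1\le CT\ell^d,\qquad S_2\le C\ell^{-1},\qquad S_3\le C\ell^{-d}.
\end{equation}
Moreover, $M$ is a sum of boundedly many nonnegative tensors $M'$ such that
\begin{equation}\label{crossed}
\sup_{\beta',\gamma}\ \sum_{\alpha,\beta,\gamma',\delta}M'_{\alpha\beta\gamma\delta}\,M'_{\alpha\beta'\gamma'\delta}\le C\ell^{-1}.
\end{equation}
The bound \eqref{crossed} also holds after any permutation of the four slots of $M'$.
\end{lemma}

\begin{proof}
Sum the free positions by \eqref{lattice}. The integral over $\theta$ then gives $CT\ell$ if one index is fixed. By \eqref{cross} it gives $C$ if at least two are fixed. By \eqref{shell}, the free momenta give $C\ell^{2d-1}$, $C\ell^{d-1}$ and $C$ for $j=1,2,3$. This proves \eqref{S}.

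Next, partition the ball $|p|\le R+1$ into boundedly many sets of diameter at most $r/8$. Let $M'$ be the restriction of $M$ in which each momentum lies in a prescribed set. If $M'\ne0$, then momenta from the sets of two different slots are at least $r/4$ apart. In particular $|p_{\beta'}-p_\gamma|\ge r/4$ in \eqref{crossed}.

Let $\theta'$ and $\theta$ be the time variables of the first and the second factor. Sum the first factor over $\beta$. This leaves $C\ell^{-d}\int\jb{D'}^{-4}d\theta'$, where $D'$ is the diameter of $\xi_\alpha,\xi_\gamma,\xi_\delta$ at time $\theta'$. Let $D$ be the diameter in the second factor. By \eqref{cross} for $\alpha$ and $\delta$,
\[
|\theta-\theta'|+|\xi_{\beta'}(\theta)-\xi_\gamma(\theta)|\le C(D+D').
\]
Hence
\[
\jb{D'}^{-4}\jb D^{-10d}\le C\jb{\theta-\theta'}^{-2}\jb{\xi_{\beta'}(\theta)-\xi_\gamma(\theta)}^{-2}\jb D^{-3d-3}.
\]
The sum over $\alpha,\gamma',\delta$ gives $C\ell^{2d-1}$. Both time integrals are $O(1)$, by \eqref{cross} for $\beta'$ and $\gamma$. The total is $C\ell^{-2d}\ell^{2d-1}$. The argument does not depend on the order of the slots.
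\end{proof}

We now define the polynomials that dominate the trees. Consider ternary trees $\tau$ in which each internal vertex carries a frequency $\omega$. For $z\in\C^I$, define $P_\tau(z)\in\C^I$ as follows. For the trivial tree, $P_\tau(z)=z$. If the root has frequency $\omega$ and subtrees $\tau_1,\tau_2,\tau_3$, then
\begin{equation}\label{P}
P_{\tau,\alpha}=\sum_{\beta,\gamma,\delta}M^\omega_{\alpha\beta\gamma\delta}\,\overline{P_{\tau_1,\beta}}\,P_{\tau_2,\delta}\,P_{\tau_3,\gamma}.
\end{equation}
Let $Y=\sum c_ww$ be a linear combination of words in the letters $a_\alpha,a_\alpha^*$. We write $Y\prec P$ if the substitution $a_\alpha\to z_\alpha$, $a_\alpha^*\to\bar z_\alpha$ turns $\sum|c_w|w$ into a polynomial whose coefficients are at most those of $P$. Set
\[
\mathfrak L=1\ \text{ in case (S)},\qquad\mathfrak L=\log\ell\ \text{ in case (F)}.
\]

\begin{lemma}\label{lem:dom}
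For $0\le s\le t$ we have $a^{(n)}(s)=\sum_jc_jY^j$, where $\sum_j|c_j|\le(C\mathfrak L)^n$, and $Y^j_\alpha\prec P_{\tau_j,\alpha}$ for some trees $\tau_j$ with $n$ internal vertices.
\end{lemma}

\begin{proof}
In case (S), Lemma \ref{lem:packet} gives $\int_0^t|V(s)|ds\le CM^0$ entrywise. Take absolute values in \eqref{trees} and extend all time integrals to $[0,t]$.

In case (F), fix $\psi\in C_c^\infty((-2,2))$ with $\psi=1$ on $[0,1]$. Let $\hat V(\omega)=\int\psi(s/t)e^{i\omega s}V(s)\,ds$. Insert a smooth partition of unity in $s/\ell$, made of integer translates of one bump function. Since $t\ge\ell$, the piece located at $s=k\ell$ is $\ell e^{i\omega k\ell}$ times a tensor of Lemma \ref{lem:packet} at $\theta=k$, and the functions $\chi_1$ form a bounded set of Schwartz functions. As $E$ is bounded, it follows that
\[
|\hat V(\omega)|\le C\jb\omega^{-2}M^\omega .
\]
For $|s|<4t$ we have $\sgn s=\sum_jb_je^{i\omega_js}$, with $\omega_j=\pi j/4t$ and $|b_j|\le C/\jb j$. Also $\1_{0<s<s'}=\frac12(\sgn(s'-s)+\sgn s)$. Hence, for $0\le s'\le t$,
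\[
\int_0^{s'}e^{i\omega s}V(s)\,ds=\frac12\sum_jb_j\Big(e^{i\omega_js'}\hat V(\omega-\omega_j)+\hat V(\omega+\omega_j)\Big).
\]
Moreover $\sum_j|b_j|\jb{\omega\pm\omega_j}^{-2}\le C\log t$, uniformly in $\omega$. By induction on \eqref{trees}, the term of each tree is a sum of exponentials in $s$ multiplied by time-independent families of the required kind. The total weight is at most $(C\log\ell)^n$.
\end{proof}

\section{Tool Box II: Gaussian estimates}\label{s:tb2}

Let $z,z',z''$ be independent standard complex Gaussian vectors in $\C^I$, with $\E|z_\alpha|^2=1$. We use the following standard facts.

\begin{itemize}
\item[(G1)] \emph{Pisier's inequality} \cite[Theorem 2.2]{Pi}. Let $F$ be a polynomial map into a finite-dimensional space with a seminorm, and let $DF$ be its real derivative. For $p\ge1$,
\[
\|F(z)-\E F\|_{L^p}\le\tfrac\pi2\|DF(z)z'\|_{L^p}.
\]
\item[(G2)] If $B$ is real-linear on $\C^I$ and $\mathsf n$ is a seminorm, then $\|\mathsf n(Bz)\|_{L^p}\le\|B\|\,\|\mathsf n(z)\|_{L^p}$. Indeed, $\|B\|z$ has the law of $Bz$ plus an independent centered Gaussian vector, and Jensen's inequality applies.
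\item[(G3)] \emph{Hypercontractivity} \cite[Chapter 5]{Ja}. A polynomial $\psi(z,\bar z)$ of degree at most $k$ satisfies $\|\psi\|_{L^p}\le(p-1)^{k/2}\|\psi\|_{L^2}$ for $p\ge2$.
\item[(G4)] The Gaussian $L^2$ space is the bosonic Fock space over $\C^I\oplus\C^I$. Multiplication by $z_\alpha$ is $B_\alpha+C_\alpha^*$, where $B_\alpha$ and $C_\alpha$ are the annihilation operators. The vectors with at most $k$ particles are the polynomials of degree at most $k$.
\end{itemize}

In this section $\log|I|\le q\le c_0\ell$, where $c_0$ is a small constant fixed in Lemma \ref{lem:lip}. We put
\[
\Theta_q=\sqrt T+\sqrt{q/\ell}.
\]
The first lemma bounds a random matrix without the logarithm that the noncommutative Khintchine inequality would give.

\begin{lemma}\label{lem:matrix}
Let $Z$ be the matrix obtained by contracting any two slots of $M^\omega$ with $z'$ and $z''$. Then its operator norm satisfies $\|Z\|_{L^q}\le C\Theta_q$.
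\end{lemma}

\begin{proof}
It suffices to treat one piece $M'$ from Lemma \ref{lem:schur}, with $Z_{\alpha\beta}=\sum M'_{\alpha\beta\gamma\delta}z'_\gamma z''_\delta$. By (G4) we write $z'=B+C^*$ and $z''=B'+C'^*$, and regard $Z$ as an operator on $\C^I$ tensored with a bosonic Fock space. We claim that on vectors $\psi=(\psi_\beta)$ with at most $k\le C\ell$ bosons,
\begin{equation}\label{Zball}
\|Z\psi\|+\|Z^*\psi\|\le C\big(\sqrt T+\sqrt{k/\ell}\big)\|\psi\| .
\end{equation}
Let $m=\lceil q/2\rceil$. Then $\E\|Z\|^{2m}\le\E\Tr(Z^*Z)^m$, and the right side is a sum of $|I|$ vacuum expectations in which at most $4m$ bosons occur. Since $|I|^{1/2m}\le e$, the lemma follows from \eqref{Zball}.

There are four terms in $Z$. For the term with $C_\gamma^*B'_\delta$, the Schur test gives
\[
\Big|\sum M'_{\alpha\beta\gamma\delta}\jb{C_\gamma\psi'_\alpha,B'_\delta\psi_\beta}\Big|\le S_2\,k\,\|\psi'\|\|\psi\| ,
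\]
where $\psi'$ may also be taken to have at most $k$ bosons. This is enough, since $k/\ell\le C\sqrt{k/\ell}$. The other mixed term is the same. The term with two annihilation operators is the adjoint of one with two creation operators. For the latter,
\[
\sum_\alpha\Big\|\sum M'_{\alpha\beta\gamma\delta}C_\gamma^*C'^*_\delta\psi_\beta\Big\|^2
=\sum M'_{\alpha\beta\gamma\delta}M'_{\alpha\beta'\gamma'\delta'}
\big\langle\psi_\beta,(\1_{\gamma=\gamma'}+C_{\gamma'}^*C_\gamma)(\1_{\delta=\delta'}+C'^*_{\delta'}C'_\delta)\psi_{\beta'}\big\rangle .
\]
We expand and apply the Schur test to each term.
\begin{itemize}
\item The term with two indicators is at most $S_1S_3\|\psi\|^2\le CT\|\psi\|^2$.
\item The term $\sum M'_{\alpha\beta\gamma\delta}M'_{\alpha\beta'\gamma'\delta}\jb{C_{\gamma'}\psi_\beta,C_\gamma\psi_{\beta'}}$ is at most $Ck\ell^{-1}\|\psi\|^2$, by \eqref{crossed}. The same holds with the roles of $\gamma$ and $\delta$ exchanged.
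\item The last term pairs $C_{\gamma'}C'_{\delta'}\psi_\beta$ with $C_\gamma C'_\delta\psi_{\beta'}$. For fixed $\beta,\gamma',\delta'$, sum first over $\gamma,\delta$ and then over $\alpha,\beta'$. This gives the row sum $S_2^2$. The term is at most $Ck^2\ell^{-2}\|\psi\|^2$.
\end{itemize}
All bounds are invariant under permutations of the slots, so they also apply to $Z^*$. This proves \eqref{Zball}.
\end{proof}

Let $\mathsf L_\tau(z)=\|DP_\tau(z)\|$ be the norm of the real derivative of $P_\tau:\C^I\to\C^I$.

\begin{lemma}\label{lem:lip}
If $\tau$ has $n\le q$ internal vertices, then $\|\mathsf L_\tau\|_{L^{q/n}}\le(C\Theta_q)^n$.
\end{lemma}

\begin{proof}
Put $m_\tau=\|\mathsf L_\tau\|_{L^{q/n}}$. For the trivial tree, $m_\tau=1$. Otherwise let $\tau_1,\tau_2,\tau_3$ be the subtrees, with $n_1+n_2+n_3=n-1$. Differentiating \eqref{P} gives $\mathsf L_\tau\le\sum_{i=1}^3\|Z_i\|\,\mathsf L_{\tau_i}$. Here $Z_i=M(Q_j,Q_k)$ is the matrix obtained by contracting two slots of $M^\omega$ with the other two factors $Q_j,Q_k$ of \eqref{P}.

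\emph{The matrices are centered.} Every monomial of $P_{\tau,\alpha}$ has one more factor $z$ than $\bar z$. Its total momentum, counted with a plus sign for $z_\beta$ and a minus sign for $\bar z_\beta$, is within $4\sqrt d\,n/\ell$ of $p_\alpha$. A monomial with nonzero expectation has as many factors $z$ as $\bar z$, and total momentum zero. Therefore $\E Q_j=0$ and $\E P_{\tau_2,\delta}P_{\tau_3,\gamma}=0$. Moreover, $\E\overline{P_{\tau_1,\beta}}P_{\tau_k,\delta}=0$ whenever $|p_\beta-p_\delta|\ge r/2$, provided that $4\sqrt d\,c_0<r/2$. We fix $c_0\le1$ in this way. By the definition of $\mathcal R$, we get $\E Z_i=0$.

\emph{Decoupling.} Let $p=q/(n_j+n_k+1)\ge1$. By (G1),
\[
\|Z_i\|_{L^p}\le\tfrac\pi2\big(\|M(DQ_j\,z',Q_k)\|_{L^p}+\|M(Q_j,DQ_k\,z')\|_{L^p}\big).
\]
Consider the first term, and define the seminorm $\mathsf n(w)=\|M(z',w)\|_{L^q(z')}$. Apply (G2) conditionally on $z$, and then H\"older's inequality. With $p'=q/(n_k+1)$, this bounds the first term by
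\[
\|\mathsf L_{\tau_j}\,\mathsf n(Q_k)\|_{L^p}\le m_{\tau_j}\|\mathsf n(Q_k)\|_{L^{p'}} .
\]
A second use of (G1) and (G2), followed by Lemma \ref{lem:matrix}, gives
\[
\|\mathsf n(Q_k)\|_{L^{p'}}\le\tfrac\pi2\,m_{\tau_k}\|\mathsf n(z'')\|_{L^{p'}}\le C\Theta_q\,m_{\tau_k}.
\]
The second term is symmetric. Hence $\|Z_i\|_{L^p}\le C\Theta_qm_{\tau_j}m_{\tau_k}$. Since $1/p+n_i/q=n/q$, H\"older's inequality gives $m_\tau\le C\Theta_q\,m_{\tau_1}m_{\tau_2}m_{\tau_3}$. The lemma follows by induction.
\end{proof}

We now return to the fermions. Put $\kappa_q=C_*\mathfrak L\,\Theta_q$, where $C_*$ is a sufficiently large constant.

\begin{proposition}\label{prop:ball}
Let $1\le n\le q/4$, $0\le s\le t$ and $|u|\le1$. Let $Y$ be $a^{(n)}(s)(u)^\#$, or its image under $\sigma$, or the adjoint of that image. Then
\[
\|Y\,\Pi_q\|\le\kappa_q^n .
\]
\end{proposition}

\begin{proof}
We use Lemma \ref{lem:dom}, and note that $\sigma$ changes each coefficient by a factor at most $\eta^{-n-1/2}$. It then suffices to prove $\|Y^\#\Pi_q\|\le(C\Theta_q)^n$ when $Y\prec P=\sum_\alpha|u_\alpha|P_{\tau,\alpha}$. Both $Y^*Y$ and $YY^*$ are bounded by their sum, so
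\[
\|Y^\#\Pi_q\|^2\le\|\Pi_q\{Y^*,Y\}\Pi_q\| .
\]
The anticommutator of two words of odd length is a signed sum over the choices of one letter from each word. Each term is the anticommutator of the two chosen letters, times the product of the remaining letters in some order. Consequently
\[
\{Y^*,Y\}\prec G:=\sum_\alpha\big(|\partial_{z_\alpha}P|^2+|\partial_{\bar z_\alpha}P|^2\big),\qquad\text{and}\qquad 0\le G\le2\mathsf L_\tau^2\ \text{ pointwise}.
\]

Identify the fermionic occupation number basis with a subset of the bosonic one. The matrix entries of $a_\alpha$ are then bounded in absolute value by those of $B_\alpha+C_\alpha^*=z_\alpha$, which are nonnegative. This property passes to adjoints and products, and the $z_\alpha,\bar z_\alpha$ commute. So $\Pi_q\{Y^*,Y\}\Pi_q$ is bounded entrywise by the compression of multiplication by $G$ to polynomials of degree at most $q$.

Let $\psi$ be such a polynomial with $\|\psi\|_{L^2}=1$, and let $p=q/2n\ge2$. By (G3) and Lemma \ref{lem:lip},
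\[
\E\big[G|\psi|^2\big]\le\|G\|_{L^p}\|\psi\|^2_{L^{2p/(p-1)}}\le2(C\Theta_q)^{2n}\Big(1+\frac2{p-1}\Big)^q\le2(C\Theta_q)^{2n}e^{8n}.\qedhere
\]
\end{proof}

\section{Leading Order Terms: Emergence of $\Col$}\label{s:lead}

In this section we consider case (S), with $T\in(0,T_0]$ and the order $n$ fixed. Constants may depend on $n$. The Taylor coefficient of order $n$ of $\nu(\mathcal A(t))$ is
\begin{equation}\label{D}
\mathcal D_n=i^n\int_{t>s_1>\dots>s_n>0}\nu\big([\mathcal V(s_n),\dots[\mathcal V(s_1),\mathcal A]\dots]\big)\,ds,
\qquad\mathcal A=\sum A_{\alpha\beta}a_\alpha^*a_\beta .
\end{equation}
To describe its limit we pass to the frame that moves with the free flow. For bounded continuous $h$, let
\[
\Col_S[h](X,p)=\Col[h^{X+Sp}](p),\qquad\text{where }h^Y(p')=h(Y-Sp',p').
\]
Let $\varphi_T(X,p)=\varphi(X+Tp,p)$. Define polynomial functionals of $h$ by
\begin{equation}\label{Lie}
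\Phi_0(S;h)=\int\varphi_T\,h\,dX\,dp,\qquad
\Phi_m(S;h)=\int_S^TD\Phi_{m-1}(S';h)\big[\Col_{S'}[h]\big]\,dS' .
\end{equation}

\begin{proposition}\label{prop:limit}
As $\ell\to\infty$, the quantity $(2\pi\lambda^2)^d\mathcal D_n$ converges to $\Phi_{n/2}(0;f_0)$ if $n$ is even, and to $0$ if $n$ is odd.
\end{proposition}

\subsection{One collision}
We call an $\ell$-dependent matrix $B$ on $I$ \emph{local} if, for every $K$,
\[
|B_{\alpha\beta}|\le C_K\,\1_{|p_\alpha-p_\beta|\le C/\ell}\,\jb{(x_\alpha-x_\beta)/\ell}^{-K}.
\]
Local matrices have bounded norm $\|\cdot\|_S$, and their products are local. The Gram matrix $J_{\alpha\beta}=\jb{\phi_\alpha,\phi_\beta}$ is local. Since $\Op(1)=1$, it acts as the identity on every slot of $V(s)$ and of $A$.

We say that a local matrix $B$ \emph{has symbol} $h$ if $\max_{\alpha,\beta}|B_{\alpha\beta}-h_\alpha J_{\alpha\beta}|\to0$. By the uniform decay, this implies $\|B-hJ\|_S\to0$, where $h$ also denotes the diagonal matrix with entries $h_\alpha$.

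\begin{lemma}\label{lem:triple}
Let $B^1,B^2,B^3$ be local. There is a local matrix $B$ such that
\[
\sum|V_{\alpha\beta\gamma\delta}(\ell\theta)|\,|V_{\alpha'\beta'\gamma'\delta'}(\ell\theta')|\,|B^1_{\beta\beta'}B^2_{\gamma\gamma'}B^3_{\delta\delta'}|\le\ell^{-3}\jb{\theta-\theta'}^{-3}B_{\alpha\alpha'},
\]
where the sum is over all indices except $\alpha,\alpha'$. The terms with $\diam(\theta)\ge K$ obey the same bound with an additional factor $1/K$.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:packet}. Momentum conservation gives $|p_\alpha-p_{\alpha'}|\le C/\ell$. Two packets whose momenta differ by $O(1/\ell)$ keep their distance up to $O(1)$. Apply \eqref{cross} to $\beta$ and $\gamma$. It follows that $|\theta-\theta'|$, and then $|x_\alpha-x_{\alpha'}|/\ell$, are bounded by a constant times the sum of $1$, the two diameters, and the three distances $|x_\beta-x_{\beta'}|/\ell$, $|x_\gamma-x_{\gamma'}|/\ell$, $|x_\delta-x_{\delta'}|/\ell$. The summand decays faster than any power of each of these five quantities, so we may extract any negative power of them. By \eqref{lattice} and \eqref{shell}, what remains is at most $C\ell^{-2d-2}\ell^{2d-1}$.
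\end{proof}

For a matrix $\Gamma$, let $\nu_\Gamma$ be the functional given by Wick's rule with $\nu_\Gamma(a_{\alpha'}^*a_\alpha)=\Gamma_{\alpha\alpha'}$. Let $Q(s,s';\Gamma)_{\alpha\alpha'}$ be the part of
\[
-\nu_\Gamma\big([\mathcal V(s'),[\mathcal V(s),a_{\alpha'}^*a_\alpha]]\big)
\]
in which three contractions join the two vertices. It is a polynomial in $\Gamma$. If $\Gamma=h$ is real and diagonal, Wick's rule gives
\begin{equation}\label{Q}
Q(s,s';h)_{\alpha\alpha'}=\frac12\sum_{\beta,\gamma,\delta}V_{\alpha\beta\gamma\delta}(s)\overline{V_{\alpha'\beta\gamma\delta}(s')}\big(\widetilde h_{\alpha'}\widetilde h_\beta h_\gamma h_\delta-h_{\alpha'}h_\beta\widetilde h_\gamma\widetilde h_\delta\big)+\text{h.c.}
\end{equation}
Put $\mathcal Q(s;\Gamma)=\int_0^sQ(s,s';\Gamma)\,ds'$.

\begin{lemma}\label{lem:symbol}
The matrix $A$ is local and has symbol $\varphi_T$. Let $h$ be real, bounded and continuous, and let $0<S\le T$. Then $\ell^2\mathcal Q(S\ell^2;h)$ is local, uniformly in $S$, and has symbol $\Col_S[h]$.
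\end{lemma}

\begin{proof}
Let $k_{\beta\alpha}=\jb{\phi_\beta,e^{-it|p|^2/2}\phi_\alpha}$. Then $A=k^*\varphi k$ and $J=k^*k$, where the middle index runs over all labels. As in Lemma \ref{lem:packet}, $k_{\beta\alpha}$ vanishes unless $|p_\alpha-p_\beta|\le C/\ell$, and it decays rapidly in $|\xi_\beta(0)-\xi_\alpha(t/\ell)|$. The first claim follows from the uniform continuity of $\varphi$.

The locality of $\ell^2\mathcal Q$ follows from Lemma \ref{lem:triple}. By the same lemma, up to an error $O(1/K)$ in each entry, we may restrict \eqref{Q} to $s-s'\le K\ell$ and $\diam(s/\ell)\le K$, where $s=S\ell^2$. Let $Y=X_\alpha+Sp_\alpha$. In the restricted sum, $X_\beta+Sp_\beta=Y+O(K/\ell)$. So $h_\beta=h^Y(p_\beta)+o(1)$, and likewise for $\gamma$ and $\delta$. By locality we may also replace $h_{\alpha'}$ by $h^Y(p_\alpha)$.

After these replacements we remove the restriction on the diameter, and sum over $\beta,\gamma,\delta$ using \eqref{mult}. Up to $O(1/K)+o(1)$, the first term of \eqref{Q} contributes $\frac12\sum_{p_1}\overline{\hat\phi_\alpha(p_1)}\hat\phi_{\alpha'}(p_1)\,m(p_1)$, where
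\[
m(p_1)=\int_0^Kd\theta\ \frac\ell{|\Lambda|^2}\sum_{p_2,p_3}W^2\chi(\ell\Delta E)^2e^{i\theta\ell\Delta E}\big(\widetilde h^Y_1\widetilde h^Y_2h^Y_3h^Y_4-h^Y_1h^Y_2\widetilde h^Y_3\widetilde h^Y_4\big).
\]
The mesh $\ell^{-2}$ is much smaller than the width $\ell^{-1}$ of the energy shell. Moreover, $\Delta E$ has no critical point in $(p_2,p_3)$ on the support of $W$. We may therefore replace the sum by an integral and use the coarea formula. Uniformly in $p_1$ and $Y$,
\[
m(p_1)\longrightarrow\frac1\pi\,\Col[h^Y](p_1)\int_0^K\int_\R\chi(y)^2e^{i\theta y}\,dy\,d\theta .
\]
As $K\to\infty$ the double integral tends to $\pi$, because $\chi$ is even and $\chi(0)=1$. The first term of \eqref{Q} thus has symbol $\frac12\Col_S[h]$, and so does its adjoint.
\end{proof}

\subsection{Graphs}
For $n\ge1$, Wick's rule writes $\mathcal D_n$ as a finite sum over graphs with $n$ vertices of degree four. Each line joins a creation slot to an annihilation slot. We regard $A$ together with its two contractions as a single line, which we call \emph{marked}. Every line then carries a local matrix. Because of the commutators in \eqref{D}, only graphs with the following property contribute:
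\begin{equation}\label{later}
\text{each vertex is joined to a vertex with a later time, or is an end of the marked line.}
\end{equation}
In particular the graphs are connected. For a graph $G$ with local matrices on its lines, let $|G|$ be the sum over all indices, and the integral over $[0,t]^n$, of the absolute value of its integrand.

If $G$ has a loop or a cut vertex, then $|G|=0$. Indeed, by parity some part of $G$ is then attached to the rest by exactly two slots of one vertex. One is a creation slot and the other an annihilation slot, since lines join slots of opposite type. By momentum conservation in that part, their momenta differ by $O(1/\ell)$. This is excluded by $\mathcal R$. So we consider only loopless graphs without cut vertices.

We recall the $st$-numbering theorem \cite{LEC}. In a connected graph without cut vertices, choose any two adjacent vertices. Then the vertices can be listed, starting with one of the two and ending with the other, so that every other vertex has a neighbor before it and a neighbor after it. We call a list \emph{admissible} if only its first vertex has no neighbor before it, and only its last vertex has no neighbor after it. Such a list is unrelated to the time ordering.

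Given an admissible list, let $n_j$ be the number of vertices with $j$ lines to preceding vertices. Then $n_0=n_4=1$, and counting lines gives $n_1=n_3$. We bound each time integral by $CM^0$ and sum the indices starting from the end of the list. By \eqref{S}, a vertex with $j=0,1,2,3,4$ contributes at most a constant times $\ell^{3d},\ell^d,\ell^{-1},\ell^{-d},\ell^{-d}$, respectively. Therefore
\begin{equation}\label{order}
|G|\le C\,\ell^{2d-n_2}\prod_{\text{lines}}\|B^{\rm line}\|_S .
\end{equation}

A \emph{strand} between two vertices $v,w$ is either a line from $v$ to $w$, or a connected subgraph together with exactly two lines attaching it to the rest, one at $v$ and one at $w$. A \emph{triple line} is a pair of vertices joined by at least three lines. We \emph{reduce} it by deleting the two vertices and three such lines, and joining the remaining ends. A graph is \emph{melonic} if successive reductions remove all its vertices.

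\begin{lemma}\label{lem:graph}
If $G$ is not melonic, then $|G|\le C\ell^{2d-1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:triple}, a reduction gives an upper bound for $|G|$ of the same form, with a local matrix on the new line. So we may assume that $G$ has no triple line, and as before no loop or cut vertex.

Call a vertex $v$ \emph{split} if the other vertices can be partitioned into two connected sets $G_1,G_2$, each joined to $v$ by two lines. Suppose that $v$ is split. Contract $G_2\cup\{v\}$ to a point. The resulting graph has no cut vertex, so it has an $st$-numbering that ends at this point. This orders $G_1$. Order $G_2$ in the same way, in reverse. The list $G_1,v,G_2$ is admissible and has $n_2\ge1$, so \eqref{order} proves the lemma. It remains to show that a split vertex exists.

Suppose that $v$ is not split. Take a spanning tree of $G-v$, and put four marks at the ends of the lines from $v$. No edge of the tree has two marks on each side. Orient each edge toward the side with at least three marks, and let $w$ be a sink. Each branch of the tree at $w$ has at most one mark. So there are four internally disjoint paths from $v$ to $w$.

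If the interiors of two of these paths were connected in $G-\{v,w\}$, take a shortest such connection. Together with the two interiors it forms a connected set with two marks. The other two interiors and $w$ form a disjoint connected set with the other two marks. These sets extend to a partition of $G-v$ into two connected sets, and $v$ would be split. As $v$ and $w$ have degree four, we conclude that $G$ consists of four strands between $v$ and $w$.

Now suppose that no vertex is split. Among all the strands so obtained, choose one whose vertex set $G'$ is nonempty and as small as possible. One exists, since there is no triple line. Take $v'\in G'$, with its partner $w'$. Only two lines leave $G'$, whereas $v'$ and $w'$ are joined by four line-disjoint paths. Hence $w'\in G'$. The complement of $G'$ is connected, so it lies in one strand between $v'$ and $w'$. The other three strands have fewer vertices than $G'$, so they are single lines. This gives a triple line, a contradiction.
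\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}
Melonic graphs have an even number of vertices, so the odd case follows from Lemma \ref{lem:graph}. Let $n=2m\ge2$ and let $G$ be melonic. A sequence of reductions groups its vertices into pairs, and each pair is joined in $G$ by four strands. By Lemma \ref{lem:triple}, the integrand of $|G|$ with respect to $\prod d\theta_v$ is at most
\[
C\ell^{2d}\prod_{\text{pairs }\{v,w\}}\ell^{-1}\jb{\theta_v-\theta_w}^{-3}.
\]
Hence the configurations in which some time lies between the two times of a pair contribute $O(\ell^{2d-1})$.

In the remaining configurations the two earliest vertices form a pair. A strand between them that does not contain the marked line is a single line, since otherwise its latest vertex would violate \eqref{later}. So they are joined by three unmarked lines. Reducing them leaves a graph of the same kind. Thus, up to $O(\ell^{2d-1})$, the term $\mathcal D_{2m}$ is the sum of the graphs built by inserting triple lines into contractions, at earlier and earlier times.

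Let $\mathcal B$ be an even polynomial in the fields. Consider the terms of $-\nu_\Gamma([\mathcal V(s'),[\mathcal V(s),\mathcal B]])$ in which the two vertices are joined by three lines and each is joined once to $\mathcal B$. They are obtained from the Wick expansion of $\nu_\Gamma(\mathcal B)$ by replacing one contraction by its double commutator. So their sum is the derivative of $\Gamma\mapsto\nu_\Gamma(\mathcal B)$ in the direction $Q(s,s';\Gamma)$. The same holds graph by graph.

Extending the earlier time of each pair down to $0$ again changes the result by $O(\ell^{2d-1})$. We conclude that $\mathcal D_{2m}=\Phi^\ell_m(0;f_0)+O(\ell^{2d-1})$, where
\[
\Phi^\ell_0(s;\Gamma)=\Tr(A\Gamma),\qquad
\Phi^\ell_m(s;\Gamma)=\int_s^tD\Phi^\ell_{m-1}(s';\Gamma)\big[\mathcal Q(s';\Gamma)\big]\,ds' .
\]

We prove by induction that $(2\pi\lambda^2)^d\Phi_m^\ell(S\ell^2;h)\to\Phi_m(S;h)$ for all $S\in[0,T]$ and all real bounded continuous $h$. For $m=0$ this is a Riemann sum. Indeed, $A_{\alpha\alpha}=2^{-d}(\varphi_T)_\alpha+o(1)$, and the points $(X_\alpha,p_\alpha)$ have density $\ell^{2d}\pi^{-d}$.

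For the inductive step, \eqref{order} gives $|D\Phi^\ell_{m-1}(s';h)[B]|\le C\ell^{2d}\|B\|_S$ for local $B$. By Lemma \ref{lem:symbol} we may therefore replace $\ell^2\mathcal Q(S'\ell^2;h)$ by $\Col_{S'}[h]J$. The factor $J$ is absorbed by the adjacent vertex or by $A$. The functionals $\Phi^\ell_{m-1}$ are polynomials of bounded degree, so their convergence for all $h$ implies that of their directional derivatives. Dominated convergence in $S'$ completes the induction. \qed

\section{Subleading Order Terms}\label{s:sub}

We now compare the true fields with the truncated series, in both cases (S) and (F). Let $\log|I|\le q\le c_0\ell$ and $q\ge100$, and assume that $\kappa_q\le1/4$. Set
\[
n_*=\lfloor q/100\rfloor,\qquad\hat a(s)=\sum_{n\le n_*}a^{(n)}(s),\qquad\mathsf r(s)=a(s)-\hat a(s),
\]
and $e(s)^2=\sum_\alpha\big(\|\mathsf r_\alpha(s)\|_\nu^2+\|\mathsf r_\alpha(s)^*\|_\nu^2\big)$.

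\begin{proposition}\label{prop:rem}
For $0\le s\le t$ we have $e(s)\le C\ell^d\,2^{-n_*}e^{C\lambda t}$.
\end{proposition}

Multiplication from the left by a true field is bounded in the norm $\|\cdot\|_\nu$. The next lemma gives a substitute for multiplication from the right by an approximate field. This is the only reason for the bounds $\eta\le f_0\le1-\eta$. We omit the time argument.

\begin{lemma}\label{lem:right}
Let $u,u',u''$ have norm at most $1$. Let $Y$ be $\mathsf r(u')^\#$ or $\mathsf r(u')^\#\hat a(u'')^\#$. Then
\[
\|Y\hat a(u)^\#\|_\nu\le C\|Y\|_\nu+C2^{-n_*}.
\]
\end{lemma}

\begin{proof}
Let $B=a^{(n)}(u)^\#$. Then $\|YB\|_\nu=\|Y\varrho^{1/2}B^\sigma\|_{\rm HS}$. For $n=0$ this is at most $\eta^{-1/2}\|Y\|_\nu$.

Let $1\le n\le n_*$, $\kappa=\kappa_q$ and $G=B^\sigma B^{\sigma*}$. For every integer $m\ge1$ we have $G\le(2\kappa)^{2n}+(2\kappa)^{2n-4mn}G^{2m}$. Hence
\[
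\|YB\|_\nu\le(2\kappa)^n\|Y\|_\nu+(2\kappa)^{n-2mn}\|Y\varrho^{1/2}G^m\|_{\rm HS}.
\]
The operator $Y$ is a difference of two terms of the form $Y_1Y_2$. In each, $\|Y_1\|\le1$ and $Y_2$ is a product of at most two factors $\hat a^\#$. Moreover,
\[
\|Y_1Y_2\varrho^{1/2}G^m\|_{\rm HS}\le\|\varrho^{1/2}Y_2^\sigma G^m\|_{\rm HS}=\|G^mY_2^{\sigma*}\Omega\| .
\]
Choose $m=\lfloor q/12n\rfloor$. Then $G^m$ and $Y_2$ each have degree at most $q/2$. So Proposition \ref{prop:ball} applies to every factor, and $\|G^mY_2^{\sigma*}\Omega\|\le C\kappa^{2mn}$. Since $2mn\ge q/6-2n\ge n_*$, we obtain
\[
\|YB\|_\nu\le(2\kappa)^n\big(\|Y\|_\nu+C2^{-n_*}\big).
\]
Summing over $n$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rem}]
By \eqref{heis} and \eqref{trees},
\[
i\partial_s\mathsf r=\mathsf V_s(a,a,a)-\mathsf V_s(\hat a,\hat a,\hat a)+\mathcal E,\qquad
\mathcal E=\sum_{\substack{n_1,n_2,n_3\le n_*\\ n_1+n_2+n_3\ge n_*}}\mathsf V_s(a^{(n_1)},a^{(n_2)},a^{(n_3)}).
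\]
We insert the representation of Lemma \ref{lem:local}. The bound $\int|u_x\rangle\langle u_x|dx\le1$ gives, for any operators $Y_x$,
\begin{equation}\label{bessel}
\sum_\alpha\Big\|\int u^0_{x,\alpha}Y_x\,dx\Big\|_\nu^2\le\int\|Y_x\|_\nu^2\,dx,
\qquad
\int\|\mathsf r(u_x^j)^\#\|_\nu^2\,dx\le e(s)^2 .
\end{equation}

The products in $\mathcal E$ have degree at most $q$. By Proposition \ref{prop:ball} and \eqref{bessel}, they contribute to the growth of $e$ at most
\[
C\lambda|\Lambda|^{1/2}\sum_{n\ge n_*}(n+1)^24^{-n}\le C\lambda\ell^d2^{-n_*}.
\]

For the difference of the cubic terms we keep the true fields on the left. Schematically,
\[
aaa-\hat a\hat a\hat a=aa\,\mathsf r+a\,\mathsf r\,\hat a+\mathsf r\,\hat a\hat a .
\]
The true fields satisfy $\|a(s)(u)\|\le|u|$. The approximate fields are removed by Lemma \ref{lem:right}. At each $x$ the difference is thus bounded by $C\sum_j\|\mathsf r(u_x^j)^\#\|_\nu+C2^{-n_*}$.

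The equation for $\mathsf r^*$ is treated in the same way, again with the true fields on the left. By \eqref{bessel},
\[
e(s')\le C\lambda\int_0^{s'}\big(e(s)+\ell^d2^{-n_*}\big)\,ds .
\]
Gr\"onwall's inequality completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s:proof}

\subsection{Proof of Theorem \ref{thm1}}
\emph{Removing the remainder.} Here $\kappa_q=C_*(\sqrt T+\sqrt{q/\ell})$. Choose $c_1\le c_0$ and $T_0$ so that $\kappa_q\le1/4$ for $q=c_1\ell$ and $T\le T_0$. Then $n_*\simeq\ell$, while $\lambda t=T\ell$. After decreasing $T_0$, Proposition \ref{prop:rem} gives $e(t)\le Ce^{-c\ell}$.

Put $\mathcal A^{n_1n_2}=\sum A_{\alpha\beta}\,a^{(n_1)}_\alpha(t)^*a^{(n_2)}_\beta(t)$, and note that $\|A\|_S\le C\|\varphi\|_\infty$. Write $a^*a-\hat a^*\hat a=a^*\mathsf r+\mathsf r^*\hat a$ and use Lemma \ref{lem:right}. This gives
\begin{equation}\label{close}
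\Big\|\mathcal A(t)-\sum_{n_1,n_2\le n_*}\mathcal A^{n_1n_2}\Big\|_\nu\le C\|\varphi\|_\infty e^{-c\ell}.
\end{equation}

\emph{The mean.} By Proposition \ref{prop:ball},
\[
|\nu(\mathcal A^{n_1n_2})|\le C\|\varphi\|_\infty\,\ell^{2d}\,4^{-n_1-n_2}.
\]
The sum of these terms over $n_1+n_2=n$ is the Taylor coefficient $\mathcal D_n$. Dominated convergence and Proposition \ref{prop:limit} give
\[
\lim_{\lambda\to0}\nu_t(\mathcal F(\varphi))=\sum_{m\ge0}\Phi_m(0;f_0).
\]

It remains to sum this series. A function $f$ is a mild solution of \eqref{UU} if and only if $h_S(X,p)=f_S(X+Sp,p)$ solves $\partial_Sh_S=\Col_S[h_S]$. The maps $\Col_S$ are uniformly bounded cubic polynomials on the space of bounded continuous functions. So for small $T_0$ there is a unique solution, and $\|h_S\|_\infty\le2$.

The functional $\Phi_m$ has degree at most $2m+1$. By \eqref{Lie}, its multilinear components have total norm at most
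\[
C\|\varphi\|_\infty\,\frac{(CT)^m}{m!}\prod_{j<m}(2j+1)\le C\|\varphi\|_\infty(CT)^m .
\]
Also by \eqref{Lie},
\[
\frac d{dS}\sum_{m\le m_0}\Phi_m(S;h_S)=D\Phi_{m_0}(S;h_S)\big[\Col_S[h_S]\big].
\]
If $T_0$ is small, the right side tends to zero as $m_0\to\infty$, uniformly in $S$. Since $\Phi_m(T;\cdot)=0$ for $m\ge1$, we obtain
\[
\sum_{m\ge0}\Phi_m(0;f_0)=\int\varphi_T\,h_T=\int\varphi\,f_T .
\]

\emph{The variance.} The square root of the variance is a seminorm. By \eqref{close} and Lemma \ref{lem:dom}, it suffices to consider an operator
\[
Y\prec P=\sum|A_{\alpha\beta}|\,\overline{P_{\tau_1,\alpha}}\,P_{\tau_2,\beta},
\]
where $\tau_j$ has $n_j\le n_*$ internal vertices. By Wick's rule, $\nu(Y^*Y)-|\nu(Y)|^2$ is the sum over the pairings with at least one line between $Y^*$ and $Y$. Each contraction is bounded in absolute value by the corresponding Gaussian covariance. So this sum is at most $\E|P-\E P|^2$. By (G1),
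\[
\|P-\E P\|_{L^2}\le C\|A\|_S\,\big\|\mathsf L_{\tau_1}|P_{\tau_2}|+\mathsf L_{\tau_2}|P_{\tau_1}|\big\|_{L^2}.
\]
Since $\E P_\tau=0$, (G1) also gives $\||P_\tau|\|_{L^4}\le C|I|^{1/2}\|\mathsf L_\tau\|_{L^4}$. With Lemma \ref{lem:lip}, and $C_*$ large enough, we get
\[
(\Var_\nu\mathcal A^{n_1n_2})^{1/2}\le C\|\varphi\|_\infty\,\ell^d\,4^{-n_1-n_2}.
\]
Summing over $n_1,n_2$ and multiplying by $(2\pi\lambda^2)^d$ proves the second part of \eqref{main}. \qed

\subsection{Proof of Theorem \ref{thm2}}
Now $\kappa_q=C_*\log\ell\,(\sqrt T+\sqrt{q/\ell})$ and $\ell^{-1}\le T\le(\log\ell)^{-13}$. Take $q=c_1\ell/(\log\ell)^2$, with $c_1$ small. Then $\kappa_q\le1/4$ and $\lambda t=o(q)$. So Proposition \ref{prop:rem} gives $e(t)\le e^{-cq}$.

For $|p|>R$ there is nothing to prove. For $|p|\le R$ we have $a_p=a(u)$ with $|u|=1$, and therefore
\[
F_t(p)=\sum_{n_1,n_2\le n_*}\nu\big(a^{(n_1)}(t)(u)^*\,a^{(n_2)}(t)(u)\big)+O(e^{-cq}).
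\]
By Proposition \ref{prop:ball}, the terms with $n_1+n_2>(\log\ell)^2$ add up to $o(1/\ell)$. For the other terms we apply that proposition with $q'=4(\log\ell)^2$. Since $T\ge1/\ell$, we have $\kappa_{q'}\le C\sqrt T(\log\ell)^2$. Hence all terms with $n_1+n_2\ge3$ add up to
\[
O\big(T^{3/2}(\log\ell)^6\big)+o(1/\ell)=o(T).
\]

By \eqref{mult}, the initial state is diagonal in momentum and $F_0\to f_0$ uniformly. The term of first order therefore vanishes. By Wick's rule, as in \eqref{Q}, the term of second order at $p=p_1$ is
\[
\frac{\lambda^2t}{|\Lambda|^2}\sum_{p_2,p_3}W^2\,\frac{1-\cos(t\Delta E)}{t\,(\Delta E)^2}\big(\widetilde F_1\widetilde F_2F_3F_4-F_1F_2\widetilde F_3\widetilde F_4\big),\qquad F_j=F_0(p_j).
\]
The kernel $(1-\cos ty)/(ty^2)$ has mass $\pi$, concentrates at $y=0$ as $t\to\infty$, and has total variation $O(t)$. The mesh of the sum is $\ell^{-2}=o(1/t)$, and $\Delta E$ has no critical point on the support of $W$. Passing to the integral and using the coarea formula, we find that this term equals $\lambda^2t\,(\Col[f_0](p_1)+o(1))$, uniformly in $p_1$ and $t$. \qed

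\begin{thebibliography}{99}

\bibitem{ACG} I. Ampatzoglou, C. Collot, P. Germain, \emph{Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting}, arXiv:2107.11819.

\bibitem{AS} P. B. Aretz, M. Salmhofer, \emph{A rigorous Keldysh functional integral for fermions}, arXiv:2508.01787.

\bibitem{BCEP1} D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, \emph{On the weak-coupling limit for bosons and fermions}, Math. Models Methods Appl. Sci. 15 (2005), 1811--1843.

\bibitem{BCEP2} D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, \emph{From the $N$-body Schr\"odinger equation to the quantum Boltzmann equation: a term-by-term convergence result in the weak coupling regime}, Comm. Math. Phys. 277 (2008), 1--44.

\bibitem{BGRR} V. Bonzom, R. Gurau, A. Riello, V. Rivasseau, \emph{Critical behavior of colored tensor models in the large $N$ limit}, Nuclear Phys. B 853 (2011), 174--195.

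\bibitem{CC} E. C\'ardenas, T. Chen, \emph{Quantum Boltzmann dynamics and bosonized particle-hole interactions in fermion gases}, arXiv preprint, 2023.

\bibitem{CH} X. Chen, J. Holmer, \emph{The derivation of the Boltzmann equation from quantum many-body dynamics}, arXiv preprint, 2023.

\bibitem{Ch} M. R. Christiansen, \emph{Hilbert--Schmidt estimates for fermionic 2-body operators}, Comm. Math. Phys. 405 (2024).

\bibitem{CG} C. Collot, P. Germain, \emph{Derivation of the homogeneous kinetic wave equation: longer time scales}, arXiv:2007.03508.

\bibitem{DH} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023), 543--724.

\bibitem{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, \emph{On the quantum Boltzmann equation}, J. Stat. Phys. 116 (2004), 367--380.

\bibitem{He} F. Hern\'andez, \emph{Quantum diffusion via an approximate semigroup property}, Probab. Math. Phys. 5 (2024).

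\bibitem{HL} T. G. Ho, L. J. Landau, \emph{Fermi gas on a lattice in the van Hove limit}, J. Stat. Phys. 87 (1997), 821--845.

\bibitem{Hu} N. M. Hugenholtz, \emph{Derivation of the Boltzmann equation for a Fermi gas}, J. Stat. Phys. 32 (1983), 231--254.

\bibitem{Ja} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{La} O. E. Lanford, \emph{Time evolution of large classical systems}, Lecture Notes in Physics 38, Springer, 1975, 1--111.

\bibitem{LEC} A. Lempel, S. Even, I. Cederbaum, \emph{An algorithm for planarity testing of graphs}, in: Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 215--232.

\bibitem{LP} J. Lukkarinen, S. Pirnes, \emph{Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators}, arXiv:2610.31374.

\bibitem{LS} J. Lukkarinen, H. Spohn, \emph{Not to normal order---notes on the kinetic limit for weakly interacting quantum fluids}, J. Stat. Phys. 134 (2009), 1133--1172.

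\bibitem{MNST} P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran, \emph{On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas}, arXiv:2605.13499.

\bibitem{N} L. W. Nordheim, \emph{On the kinetic method in the new statistics and its application in the electron theory of conductivity}, Proc. Roy. Soc. London A 119 (1928), 689--698.

\bibitem{Pi} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\bibitem{Sp} H. Spohn, \emph{Quantum kinetic equations}, in: On Three Levels, NATO ASI Series B 324, Plenum, 1994, 1--10.

\bibitem{UU} E. A. Uehling, G. E. Uhlenbeck, \emph{Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I}, Phys. Rev. 43 (1933), 552--561.

\end{thebibliography}

\end{document}
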